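\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lemm}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{coro}[teor]{Corollary}
\newtheorem{defi}[teor]{Definition}
\newtheorem{osse}[teor]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\mathbf v}
\newcommand{\n}{\mathbf n}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
\newcommand{\II}{\mathrm{II}}
\newcommand{\jump}[1]{[\![#1]\!]}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Navier--Stokes/Allen--Cahn through neck singularities]{Uniqueness and sharp interface limit through neck singularities for a non-isothermal Navier--Stokes/Allen--Cahn model}
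\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a Navier--Stokes/Allen--Cahn system with latent heat in three dimensions, and its sharp interface limit, a two-phase flow with surface tension and kinetic undercooling. Neither system has a comparison principle. We prove that weak solutions of the limit problem, in a subcritical class, are unique as long as all singularities of the interface are spherical or cylindrical, in particular through pinch-off. On the same time interval the solution depends continuously on the data, and the phase-field solutions converge to it without any energy convergence assumption. For generic initial surfaces and weak coupling, these results hold for all times.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns two viscous incompressible phases of equal density which exchange latent heat, and their description beyond the times at which the interface changes topology. We work on the torus $\Omega=\R^3/\mathbb Z^3$. Writing $D_t=\partial_t+\ve\cdot\nabla$, the diffuse interface model for the velocity $\ve$, the order parameter $\vp$ and the temperature $\theta$ is
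\begin{align}
D_t\ve-\nu\Delta\ve+\nabla p&=-\tfrac34\sigma\dv(\eps\nabla\vp\otimes\nabla\vp),\qquad\dv\ve=0,\label{NS}\\
D_t\vp&=\Delta\vp-\eps^{-2}W'(\vp)+\eps^{-1}(1-\vp^2)\theta,\label{AC}\\
D_t(\theta+\lambda\psi(\vp))&=\kappa\Delta\theta.\label{heat}
\end{align}
Here $W(s)=\frac12(1-s^2)^2$ and $\psi(s)=\frac34\int_{-1}^s(1-r^2)\,dr$. The viscosity $\nu$ and the conductivity $\kappa$ are positive constants, while the surface tension $\sigma$ and the latent heat $\lambda$ are nonnegative constants. As $\eps\to0$ one expects a phase $A(t)$, with indicator $\chi$, outer normal $\n$, mean curvature vector $H\n$ and normal velocity $V$, such that
\begin{align}
D_t\ve-\nu\Delta\ve+\nabla p&=\sigma H\n\,|\nabla\chi|,\qquad\dv\ve=0,\label{sNS}\\
V&=H+\ve\cdot\n+\theta\quad\text{on }\partial A(t),\label{sV}\\
D_t(\theta+\lambda\chi)&=\kappa\Delta\theta.\label{sheat}
\end{align}
For $\lambda=0$, $\theta=0$ this is the Navier--Stokes/mean curvature flow. For $\sigma=0$, $\ve=0$ it is the Stefan problem with surface tension and kinetic undercooling.

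Phase-field models are used because they pass through topological changes. The basic question is therefore whether they select a well-defined sharp interface evolution after such a change. The available results for coupled systems are of two kinds. As long as the limit interface is smooth, convergence is known from asymptotic expansions \cite{AF,AFLM,CC} and from the relative energy method \cite{HL}. Beyond singularities, one has convergence along subsequences to weak solutions which may carry hidden interfaces and are not known to be unique. See \cite{So,MR} for the Stefan problem, \cite{LST} for shear-thickening fluids, and \cite{LT} for Newtonian fluids in two dimensions; the last paper also discusses Poiatti's varifold solutions in three dimensions. For a non-isothermal system, Abels, Marveggio and Poiatti \cite{AMP} obtain $BV$ solutions in the limit under an energy convergence hypothesis in the spirit of \cite{LS,LaS}. Their work is our starting point.

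Much more is known for the scalar Allen--Cahn equation. It converges to the level set flow when the latter does not fatten \cite{ESS}. There is no fattening at spherical and cylindrical singularities \cite{HW,CHH}, and generically no other singularities occur in $\R^3$ \cite{BK,CCMS}. This theory rests on the comparison principle. Without that principle, there are short-time uniqueness results for more regular nonlocal couplings \cite{BLM}, results in radial symmetry \cite{GNS}, and a stability theorem for planar multiphase flow past the disappearance of a circular grain \cite{FHMM}. We know of no uniqueness theorem through a pinch-off for either of the two special cases above.

We prove that \eqref{sNS}--\eqref{sheat} is well posed through spherical and cylindrical singularities, and that it is the limit of \eqref{NS}--\eqref{heat} with convergence of the interface energies (Theorems \ref{thm:uniq} and \ref{thm:limit}). No symmetry, smallness or nondegeneracy is assumed, and the singular set need not be discrete. For generic initial surfaces and weak coupling the solution is global (Corollary \ref{cor:gen}).

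The difficulty is the following. Where the curvature is of order $1/\rho$, delaying the interface by a time $\delta$ changes $\ve$ and $\theta$ by about $\delta\rho^{-2}$. Since $\rho^{-2}$ is not integrable up to a singular time, Gronwall's lemma fails. We show that $\delta\rho^{-2}$ is in fact an upper bound for the difference of any two solutions (Proposition \ref{prop:diff}), and that an error of exactly this size can be absorbed. Indeed, if two nested surfaces are at distance $\eta$, their mean curvatures at closest points differ by about $\eta\rho^{-2}$ or more. We therefore compare one solution with a delayed copy of the other, kept at distance $\eta=\Lambda\delta$ with $\Lambda$ large. As the interface moves with speed $1/\rho$, this offset costs only a delay $\Lambda\delta\rho\ll\delta$. Time shifts near mean convex singularities are taken from Hershkovits and White \cite{HW}, and the singularity models come from Choi, Haslhofer and Hershkovits \cite{CHH}. Weighting the difference of two solutions by the curvature scale is inspired by \cite{BK2}.

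\medskip
\paragraph{\bf Outline.} Section \ref{sec:model} describes the structure of the model, Section \ref{sec:not} fixes the notation, and Section \ref{sec:main} states the results. A priori estimates are derived in Section \ref{sec:apriori}, and the singularities are analysed in Section \ref{sec:structure}. Uniqueness is proved in Section \ref{sec:uniq} and the sharp interface limit in Section \ref{sec:sharp}. The appendix states the results we quote.

\section{Structure of the phase-field model}\label{sec:model}
System \eqref{NS}--\eqref{heat} is a simplified, Caginalp-type counterpart of the model in \cite{AMP}. The coefficients are constant, $\theta$ is the deviation from the equilibrium temperature, and the heat balance is linearized, so that dissipative heating is absent. The factor $1-\vp^2$ in \eqref{AC}, used in \cite{So}, keeps $\vp$ in $(-1,1)$.

With $c_0=4/3$ and $\n=-\nabla\vp/|\nabla\vp|$ (arbitrary where $\nabla\vp=0$), set
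\begin{gather*}
m=\sqrt{\eps/c_0}\,|\nabla\vp|,\quad b=\frac{1-\vp^2}{\sqrt{c_0\eps}},\quad
\sH=\frac{\eps\Delta\vp-W'(\vp)/\eps}{\sqrt{c_0\eps}},\quad \sV=\sqrt{\eps/c_0}\,\partial_t\vp,\\
e=\tfrac12(m^2+b^2),\qquad \xi=\tfrac12(m^2-b^2),\qquad\mu_t=e\,dx .
\end{gather*}
Thus $\mu_t$ is the interface energy and $\xi$ is the discrepancy. Equation \eqref{AC} reads $\sV=\sH+m\,\ve\cdot\n+b\theta$. Direct computation gives
\begin{gather}
\nabla\psi(\vp)=-mb\,\n,\qquad\partial_t\psi(\vp)=b\sV,\qquad\dv(eI-m^2\n\otimes\n)=\sH m\,\n,\label{ident}\\
\frac{d}{dt}\int\phi\,d\mu_t=\int\partial_t\phi\,d\mu_t+\int\sV(m\,\n\cdot\nabla\phi-\phi\sH)\,dx\label{epsBrakke}
\end{gather}
for every $\phi\in C^1$. Up to a gradient, the pair $U=(\ve,\theta)$ is driven by the source
\begin{equation}\label{Feps}
F=\big(\sigma\sH m\,\n,\,-\lambda b(\sH+b\theta)\big)\,dx\,dt .
\end{equation}

\section{Notation and functional setting}\label{sec:not}
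\begin{enumerate}[label=(N\arabic*),leftmargin=*]
\item \textbf{Space-time.} For $X=(x,t)$ let $|X|=\max\{|x|,|t|^{1/2}\}$. The ball of this metric, intersected with the time interval under consideration, is $Q_r(X)$. By contrast, $\dist$ denotes the \emph{Euclidean} distance in $\Omega\times\R$. H\"older and Sobolev spaces on space-time are parabolic, and $\alpha=1/4$. Rescaling by $r$ divides lengths by $r$ and times by $r^2$, and replaces $U$ by $rU$.

\item \textbf{Measures.} We write $d\mu=d\mu_t\,dt$ and call $\M=\operatorname{spt}\mu$ the track. We set
\[
\N(T)=\sup_{t\le T,\ x,\ r\le1}\frac{\mu_t(B_r(x))}{r^2}+\sup_{t\le T}\|U(t)\|_{L^8(\Omega)}+\Big(\int_0^T\!\!\int|U|^8\,d\mu\Big)^{1/8}.
\]
Sobolev functions are identified with their precise representatives.

\item \textbf{Gaussian densities.} Extending $\mu_t$ periodically, let
\[
\Theta_t(x,\tau)=\int_{\R^3}\frac{e^{-|x-y|^2/4\tau}}{4\pi\tau}\,d\mu_t(y),\qquad\Theta(x,t)=\lim_{\tau\to0}\Theta_{t-\tau}(x,\tau).
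\]
The constant $\Upsilon\in(\sqrt{2\pi/e},2)$ is fixed in Theorem \ref{A:CHH}.

\item \textbf{Kernels.} Let $K$ be the kernel of $\operatorname{diag}(\mathbb Pe^{\nu t\Delta},e^{\kappa t\Delta})$, with $\mathbb P$ the Leray projector, extended by zero to $t<0$. For bounded $t>0$ we have $|\nabla^k\partial_t^jK(X)|\le C|X|^{-3-k-2j}$. The heat block is smooth across $t=0$ away from the origin. Duhamel's formula reads
\begin{equation}\label{Duh}
U=U^0+U^{\mathrm b}+K*F,\qquad U^{\mathrm b}=-\nabla K*(\ve\otimes U),
\end{equation}
where $U^0$ is the linear evolution of the initial datum. It holds at Lebesgue points where $K*F$ converges absolutely, as one sees by applying $e^{\tau\Delta}$ and letting $\tau\to0$.
\end{enumerate}

\section{Main results}\label{sec:main}
\subsection{Assumptions on the data}
We fix $\nu,\kappa>0$. The \emph{data} are $\sigma,\lambda\ge0$, a smooth $U_0=(\ve_0,\theta_0)$ with $\dv\ve_0=0$, and an open set $A_0$ with smooth boundary. The phase field starts from $\tanh(d_0/\eps)$. Here $d_0$ is smooth, positive in $A_0$, negative outside $\overline{A_0}$, equal to the signed distance near $\partial A_0$, and $|\nabla d_0|\le1$. We say that data converge if $\sigma,\lambda$ converge and $U_0,A_0,d_0$ converge smoothly.

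\subsection{Uniqueness through neck singularities}
\begin{defi}[Weak solution]\label{def:weak}
A weak solution $S=(\chi,U)$ on $[0,T)$ consists of $\chi\in C([0,T);L^1(\Omega;\{0,1\}))$ and $U\in L^2_{loc}([0,T);H^1(\Omega))$, with the following properties.
\begin{enumerate}
\item (Interface) There are measures $\mu_t$, left-continuous in $t$, with $\mu_t=|\nabla\chi(t)|$ for $t=0$ and for a.e.\ $t$. They have generalized mean curvature $H\n\in L^2_{loc}(\mu)$, and $\N(T')<\infty$ for all $T'<T$.
\item (Balance laws) $\chi(0)=\chi_{A_0}$, and \eqref{sNS}, \eqref{sheat} hold in distributions with initial datum $U_0$.
\item (Motion law) $\partial_t\chi=V\mu$, where $V=H+\ve\cdot\n+\theta$.
\item (Brakke's inequality) For all $t_1<t_2$ and $0\le\phi\in C^1$,
\begin{equation}\label{Brakke}
\int\phi\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+V(\n\cdot\nabla\phi-\phi H)\big)\,d\mu .
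\end{equation}
\end{enumerate}
It is a \emph{neck solution} if $\Theta<\Upsilon$ on $\Omega\times(0,T)$.
\end{defi}

A weak solution satisfies \eqref{Duh} with
\begin{equation}\label{Fsharp}
F=\big(\sigma H\n,-\lambda(H+\theta)\big)\mu=\big(\sigma\dv(P\mu),-\lambda(\partial_t\chi+\dv(\chi\ve))\big),\qquad P=I-\n\otimes\n .
\end{equation}
By Lemma \ref{lem:blow}, it is a neck solution if and only if all its tangent flows are planes, spheres or cylinders of multiplicity one.

\begin{teor}[Uniqueness]\label{thm:uniq}
Let $S$ be a neck solution on $[0,T)$. Then every weak solution on $[0,T)$ with the same data coincides with $S$.
\end{teor}

\subsection{Existence and sharp interface limit}
\begin{teor}[Well-posedness and unconditional convergence]\label{thm:limit}
For any data the following hold.
\begin{enumerate}
\item[1)] (Existence) There is a neck solution $S$ on a maximal interval $[0,T^*)$, with $T^*>0$. If $T^*<\infty$, then either $\N(t)\to\infty$ as $t\to T^*$, or $\Theta(x,T^*)\ge\Upsilon$ for some $x$.
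\item[2)] (Sharp interface limit) Let $T<T^*$. For small $\eps$ the smooth solution of \eqref{NS}--\eqref{heat} exists on $[0,T]$. As $\eps\to0$, without passing to a subsequence,
\[
(\psi(\vp_\eps),U_\eps)\to(\chi,U)\ \text{ in }C([0,T];L^p(\Omega))\text{ for all }p<\infty,
\]
and $\mu^\eps_t\to|\nabla\chi(t)|$ as measures for a.e.\ $t$. Moreover
\begin{equation}\label{encon}
\int_0^T\mu_t^\eps(\Omega)\,dt\to\int_0^T|\nabla\chi(t)|(\Omega)\,dt .
\end{equation}
\item[3)] (Continuous dependence) Along converging data, $\liminf T_j^*\ge T^*$, and the solutions converge to $S$ in the sense of 2).
\end{enumerate}
\end{teor}

Property \eqref{encon} is the analogue of the hypothesis made in \cite{AMP}.

\begin{coro}[Generic global well-posedness]\label{cor:gen}
There is an open and dense class of smooth sets $A_0\Subset B_{1/4}$ with the following property. If $\sigma$, $\lambda$ and $U_0$ are sufficiently small, depending on $A_0$, then $T^*=\infty$ and the interface disappears in finite time.
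\end{coro}

\begin{osse}
At regular times of the mean curvature flow of $\partial A_0$, Theorem \ref{A:KT} shows that the weakly coupled interface is a graph over that flow. So a thin dumbbell does split, and the results cover actual changes of topology. By \eqref{pack} below, a neck solution is regular at almost every time.
\end{osse}

\begin{osse}
We do not continue the solution past other singularities, such as the collision of two drops or a blow-up of $\N$. Uniqueness is proved in the subcritical class $\N<\infty$, not in the energy class. The temperature-dependent coefficients and dissipative heating of \cite{AMP} are not covered.
\end{osse}

\section{A priori estimates}\label{sec:apriori}
In this section we treat at once weak solutions ($\eps=0$) and smooth phase-field solutions with $\eps>0$ small. We assume $\N(T)\le N$. Constants depend on $N$, $T$ and bounds for the data. Let $h=|H|$ if $\eps=0$, and $h=|\sH|/\sqrt e$ otherwise. In both cases $|F|\le C(h+|U|)\mu$.

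\begin{lemm}[Potential estimates]\label{lem:pot}
Let $0<r\le1/2$.
\begin{enumerate}[label=(\alph*)]
\item For every cylinder, $\int_{Q_r}h^2\,d\mu\le Cr^2$ and $|F|(Q_r)\le Cr^3$.
\item We can write $U=U_r+R_r$, where $|U_r|\le C|\log r|$, $\|U_r\|_{C^\alpha}\le C(r)$, and
\[
\|R_r\|_{L^2(\mu)}+\sup_t\|R_r(t)\|_{L^1}\le Cr^{1/2}.
\]
Moreover, $U$ is bounded in $L^p(\mu)$ and in $L^\infty(0,T;L^p)$ for every $p<\infty$.
\item If $\|dF/d\mu\|_{L^8(Q_r(X),\mu)}\le Lr^{-1/2}$, then $|U|\le C(L)|\log r|$ and $[U]_\alpha\le C(L)r^{-\alpha}$ in $Q_{r/2}(X)$.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) Test \eqref{Brakke} or \eqref{epsBrakke} with the square of a cutoff for $B_r$. Young's inequality gives $\int_{Q_r}h^2d\mu\le Cr^2+C\int_{Q_{2r}}|U|^2d\mu$. Since $\mu(Q_r)\le Cr^4$, the last integral is at most $Cr^3$. The bound for $F$ follows by Cauchy--Schwarz.

(b) Since $\ve\otimes U\in L^\infty(0,T;L^4)$, the field $U^0+U^{\mathrm b}$ is bounded in $C^\alpha$. Let $R_r$ be the part of $K*F$ coming from times $s\in(t-r^2,t)$. By (a), each dyadic shell $|X-Y|\simeq R\ge r$ contributes at most $C$ to $U_r$. The H\"older bound holds because the mass of $F$ at time $s$ is bounded in $L^2(ds)$. We have
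\[
\int|K(x-y,\tau)|\,d\mu_s(y)\le C\tau^{-1/2},\qquad\int_\Omega|K(x,\tau)|\,dx\le C(1+|\log\tau|).
\]
Schur's test and Cauchy--Schwarz give the bounds on $R_r$. Taking $r=2^{-j}$, we get $\mu(\{|U|>Cj\})\le\mu(\{|R_r|>1\})\le C2^{-j}$. The same argument applies to Lebesgue measure at each time.

(c) For the part of $F$ in $Q_r(X)$, rescale by $r$ and use H\"older's inequality. The kernel bounds give $\|K(X_1-\cdot)-K(X_2-\cdot)\|_{L^{8/7}(\mu)}\le C|X_1-X_2|^{1/2}$ on the unit cylinder. A shell of radius $R\ge r$ contributes at most $C$ to $U$, and at most $C|X_1-X_2|/R$ to $U(X_1)-U(X_2)$. For the source times between $t_1$ and $t_2$, the last bound follows from (a) and Cauchy--Schwarz.
\end{proof}

The next lemma is a variant of the discrepancy estimates in \cite{I1,So,TT}.

\begin{lemm}[Discrepancy]\label{lem:disc}
If $\eps>0$ is small, then
\[
|U|\le C|\log\eps|,\quad|\nabla U|\le C/\eps,\quad[\nabla\vp]_{1/2}\le C\eps^{-3/2},\quad e\le2/\eps,\quad\xi\le\eps^{1/4}(e+1).
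\]
\end{lemm}

\begin{proof}
Consider an initial interval on which $\eps|U|\le1$. After rescaling by $\eps$, \eqref{AC} is a heat equation with bounded drift and bounded right-hand side. Hence $\vp$ is bounded in $W^{2,1}_{10}$ on unit cylinders. This gives the H\"older bound, and shows that the $L^{10}$-means of $F$ over cylinders of radius $\eps$ are at most $C\eps^{-2}$. Splitting $K$ at distance $\eps$ and using Lemma \ref{lem:pot}(a), we obtain $|K*F|\le C|\log\eps|$ and $|\nabla K*F|\le C/\eps$. So $|U|\le C|\log\eps|$, and the restriction $\eps|U|\le1$ is never reached. Splitting the time integral at $t-\eps^2$ gives
\[
\|\nabla U^{\mathrm b}\|_\infty\le C\eps\|U\|_\infty\|\nabla U\|_\infty+C|\log\eps|\,\|U\|_\infty^2 ,
\]
and the gradient bound follows.

Put $q=1-\vp^2$, $G=\eps^{3/4}q$ and $\pi(\vp)=\eps^{-1}\sqrt{2(W+G)}$. Define $z=z(\vp)$ by $dz=d\vp/\pi$, and let $k=q/(\eps\pi)\le1$. Then
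\[
D_tz=\Delta z+\pi'(|\nabla z|^2-1)+\frac{G'}{\eps^2\pi}+k\theta,
\]
and $|\nabla z|<1$ initially. Both $G'$ and $\pi'$ have the sign of $-\vp$, and one checks that $|\pi k'|\le1/\eps$. At a first point where $|\nabla z|=1$ we would therefore have
\[
0\le\eps^{-2}(G''-G'\pi'/\pi)+|\pi k'\theta|+|\nabla\theta|+|\nabla\ve|\le-2\eps^{-5/4}+C|\log\eps|/\eps<0 .
\]
Thus $|\nabla\vp|\le\pi$. It follows that $e\le2/\eps$ and $c_0\xi\le\eps^{-1/4}q\le\frac12\eps^{1/4}(q^2/\eps+1)$.
\end{proof}

\begin{lemm}[Monotonicity]\label{lem:mono}
For $0\le s\le t\le T$ and $\eps^2<\tau\le1$,
\begin{equation}\label{mono}
\Theta_t(x,\tau)\le\Theta_s(x,\tau+t-s)+C(t-s)^{1/2}+C\eps^{1/8}.
\end{equation}
\end{lemm}

\begin{proof}
Let $\Phi$ be the Gaussian in (N3) with parameter $\tau'=\tau+t-t'$. Insert it in \eqref{epsBrakke}, use the last identity in \eqref{ident}, and complete the square as in \cite{I1}. This gives
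\[
\frac{d}{dt'}\int\Phi\,d\mu_{t'}\le C\int\Phi|U|^2\,d\mu_{t'}+\frac1{2\tau'}\int\Phi\,\xi\,dx .
\]
For $\eps=0$ the same follows from \eqref{Brakke}, without the last term. The first term is at most $C\tau'^{-1/4}\|U\|^2_{L^8(\mu_{t'})}$, whose integral is at most $C(t-s)^{1/2}$. The second is at most $C\eps^{1/4}/\tau'$ by Lemma \ref{lem:disc}.
\end{proof}

Suppose that \eqref{mono} holds with $\eps=0$ for a family of measures that are integral varifolds for a.e.\ $t$. Then $\Theta$ exists, is upper semicontinuous, and bounds the multiplicity from above. In particular $\Theta\ge1$ on $\M$. Also $\Theta(x,t)\le1+C\sqrt t$ for small $t$. Since $\Theta(\cdot,t)$ depends only on earlier times, we obtain:
\begin{equation}\label{open}
\text{if $\Theta<\Upsilon$ for $0<t\le t_0$, where $t_0\ge0$, then $\Theta<\Upsilon$ for slightly larger $t$.}
\end{equation}

\section{Structure of neck solutions}\label{sec:structure}
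We call a point of $\M$ \emph{regular} if $\M$ is a $C^{2,\alpha}$ graph $x_3=f(x',t)$ near it, in suitable coordinates, and \emph{singular} otherwise. By (3) in Definition \ref{def:weak}, $\chi$ is locally constant off $\M$. On a graph, with $\n$ pointing upwards,
\begin{equation}\label{graph}
\partial_tf=\Big(\delta_{ij}-\frac{\partial_if\,\partial_jf}{1+|\nabla f|^2}\Big)\partial_{ij}f+\ve\cdot(-\nabla f,1)+\theta\sqrt{1+|\nabla f|^2}.
\end{equation}

\subsection{Intermediate results}
\begin{lemm}[Blow-up limits]\label{lem:blow}
Let $S$ be a weak solution, and let $r_k\to0$ and $X_k\to X_0$, where $X_0$ has positive time and $\Theta(X_0)<\Upsilon$. Along a subsequence, the rescalings by $r_k$ about $X_k$ converge to the empty flow or to one of the flows in Theorem \ref{A:CHH}. The tracks converge locally in Hausdorff distance. At each time the phases converge in $L^1_{loc}$ to one side of the limit. Near regular points of the limit, the tracks are graphs that are bounded in $C^{2,\alpha}$ and converge in $C^2$.

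Moreover, every weak solution is regular on some interval $[0,t]$.
\end{lemm}

\begin{proof}
The rescaled forcing has norm at most $Cr_k^{1/2}$ in $L^8(\mu)$. By Theorem \ref{A:comp}, a subsequence converges to an ancient integral Brakke flow. Its entropy is at most $\Theta(X_0)<2$ by \eqref{mono}, and \eqref{mono} also gives Hausdorff convergence. By Lemma \ref{lem:pot}(a),
\[
\int_{B_R}|\chi(t)-\chi(s)|\,dx\le CR^2|t-s|^{1/2}\qquad\text{for }|t-s|\le R^2 .
\]
This bound is scale invariant, so the phases converge and the limit satisfies it as well. Since the multiplicity is less than $2$, Theorem \ref{A:comp} shows that the limit is cyclic and that $\mu_t=|\nabla\chi(t)|$ for a.e.\ $t$.

At a point of density one, a tangent flow of the limit is a plane for $t<0$, and it is contained in that plane for $t>0$. The phases on its two sides cannot jump in time, so the plane does not disappear. By Theorem \ref{A:KT} the limit is unit-regular, and Theorem \ref{A:CHH} applies.

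Near a regular point of the limit, Theorem \ref{A:KT} gives graphs bounded in $C^{1,1/2}$. Since $H,V\in L^2$, they are $W^{2,1}_2$ solutions of \eqref{graph}. Linear theory bounds them in $W^{2,1}_8$. By Lemma \ref{lem:pot}(c), the rescaled fields $r_kU$ then tend to zero in $C^\alpha$, and Schauder estimates conclude.

For the last claim, extend $\mu_t=\mu_0$ and $\chi=\chi_{A_0}$ to $t<0$. This is a flow with bounded forcing $-H\n$ there. Its tangent flows at $t=0$ are static planes, so the argument above applies. In its last step we use the Schauder estimate for the initial value problem.
\end{proof}

\begin{lemm}[Single layer potentials]\label{lem:layer}
Let $f,f_1,f_2$ be bounded in $C^{2,\alpha}$ on a cylinder of bounded size in $\R^2\times\R$, and let $g$ vanish near its lateral boundary. With $\widetilde K=r^3K(r\,\cdot,r^2\,\cdot)$ and $r$ small, set
\[
\mathcal L[f,g](x,t)=\iint\widetilde K\big(x-(y,f(y,s)),t-s\big)g(y,s)\,dy\,ds .
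\]
Then, on bounded sets and uniformly in $r$,
\[
|\mathcal L[f,g]|\le C\|g\|_{L^8},\qquad|\nabla\mathcal L[f,g]|\le C\|g\|_{C^\alpha},\qquad|\mathcal L[f_1,g]-\mathcal L[f_2,g]|\le C\|(f_1-f_2)g\|_{C^\alpha}.
\]
\end{lemm}

\begin{proof}
Let $\varrho=|(y-x',s-t)|$. The first bound holds because $\varrho^{-3}\in L^{8/7}$. For the second we may use the kernel of $\R^3$, since the difference has bounded spatial derivatives. Let $(x,t)$ be off the graph. Replace $g$ by $g(x',t)$, and $f$ by its spatial tangent plane at $(x',t)$. The errors in the integrand are at most $C\|g\|_{C^\alpha}\varrho^{\alpha-4}$, which is integrable. Extending the integral to the whole plane costs another bounded error. The integral of $\nabla K$ over a plane is a constant tensor times the derivative of a one-dimensional heat kernel, and the time integral of the latter is uniformly bounded. As $\mathcal L$ is continuous, this proves the second bound. The third follows from the second, because along $f_\tau=f_2+\tau(f_1-f_2)$ we have $\frac{d}{d\tau}\mathcal L[f_\tau,g]=-\partial_3\mathcal L[f_\tau,(f_1-f_2)g]$.
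\end{proof}

\subsection{The curvature scale}
Let $S$ be a neck solution defined beyond time $T$. Let $\II$ be the second fundamental form, with $|\II|=\infty$ at singular points. On $\Omega\times[0,T]$ define
\[
\rho(X)=\min\Big\{1,\ \inf_{Y\in\M\cap\{t\le T\}}\Big(\frac1{1+|\II|(Y)}+|X-Y|\Big)\Big\}.
\]
This function is $1$-Lipschitz for the parabolic metric and vanishes exactly on the singular set. From now on, constants may depend on $S$.

\begin{prop}\label{prop:struct}
There are $c,C>0$ such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item If $X\in\M$ and $\rho(X)>0$, then $\M\cap Q_{c\rho(X)}(X)$ is a graph. After rescaling by $\rho(X)$, its $C^{2,\alpha}$ norm is at most $C$.
\item $|H|\ge c/\rho$ on $\M\cap\{0<\rho\le c\}$. Near each singular point, $H$ has a single sign.
\item Let $R\le C$, and let $n(s)$ be the number of cylinders of radius $s$ needed to cover $Q_R(X)\cap\{\rho\le s\}$. Then
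\begin{equation}\label{pack}
\sum_{s=2^{-j}\le R}n(s)s^2\le CR^2 .
\end{equation}
In particular the singular set is $\mu$-null, and $\int_{Q_R}\rho^{-3}\,dx\,dt\le CR^2$.
\item $|U|\le C\log(2/\rho)$ and $|\nabla U|\le C/\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
By compactness it suffices to consider small $\rho$. Suppose that $\rho(X_k)\le r_k\to0$, and take a blow-up limit as in Lemma \ref{lem:blow}. It is neither empty nor a plane, since otherwise $C^2$ convergence would contradict $\rho(X_k)\le r_k$. So it is a sphere, a cylinder, a bowl or an oval. All these flows bound convex sets and have $H\ne0$ at every regular point. Their singular points are limits of earlier regular points with unbounded curvature.

If $X_k\in\M$ and $r_k=\rho(X_k)$, the origin is therefore a regular point of the limit. Arguing by contradiction, we obtain (a) and the first claim in (b).

For $X=(x,t)\in\M$, let $\bar\chi(X,r)$ be the mean of $\chi(t)$ over $B_r(x)$. In the four limits above, the convex side fills less than half of any ball centred on the track. Hence there is $r_1>0$ such that $\bar\chi(X,r)\ne\frac12$ whenever $r>0$ and $\rho(X)\le r\le r_1$. For the same reason, $\bar\chi(X,\rho(X))-\frac12$ has the sign of $H(X)$ when $\rho(X)$ is small. By continuity in $r$, this is the sign of $\bar\chi(X,r_1)-\frac12$, which is locally constant in $X$. This proves (b).

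The same compactness argument shows that if $\rho(X)\le s\le r_1$, then
\[
\int_{Q_{4s}(X)\cap\{\rho\ge cs\}}H^2\,d\mu\ge cs^2 .
\]
For each dyadic $s$, apply this to a maximal $s$-separated subset of $Q_R\cap\{\rho\le s\}$. On the domains of integration $cs\le\rho\le5s$, so their overlap is bounded, also across scales. Lemma \ref{lem:pot}(a) now gives \eqref{pack}.

For (d), let $r=c\rho(X)$ with $c$ small. Lemma \ref{lem:pot}(c) applies in $Q_r(X)$ and gives the first bound, together with $[U]_\alpha\le Cr^{-\alpha}$. After rescaling, the part of $K*F$ coming from $Q_r(X)$ is thus a single layer potential with density bounded in $C^\alpha$. By Lemma \ref{lem:layer} its gradient is at most $C/r$. A shell of radius $R\ge r$ contributes at most $C/R$. In $\nabla U^{\mathrm b}$, the near part is at most $C\log^2(2/r)$ by the H\"older bound. A shell contributes at most $CR^{-5}\int_{Q_R}\rho^{-1}\le C/R$, by (c) and H\"older's inequality.
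\end{proof}

\section{Uniqueness through neck singularities}\label{sec:uniq}
\subsection{Intermediate result}
Let $S,S'$ be neck solutions with the same data, defined beyond $T$, which coincide up to a time $t_0\in[0,T)$. Primes refer to $S'$. Let $\D$ be the open set of points outside $\M\cup\M'$ where $\chi\ne\chi'$. For $t_1>t_0$ define
\[
\delta(t_1)=\sup_{X=(x,t)\in\D,\ t<t_1}\min\big\{t_1-t,\ \max\{\dist(X,\M),\dist(X,\M')\}\big\}\le t_1-t_0 ,
\]
with $\sup\emptyset=0$.

\begin{prop}[Difference estimate]\label{prop:diff}
There are $C,\tau_0>0$ with the following property. Let $t_1\le t_0+\tau_0$, and let $\delta>0$ satisfy $\delta(t_1)\le\delta\le t_1-t_0$.
\begin{enumerate}[label=(\alph*)]
\item Let $0\le\gamma\le4\delta$, with $\gamma=0$ if $t_0=0$. For $t\in[t_0,t_1]$,
\[
|U(x,t-\gamma)-U'(x,t)|\le C\delta\,\min\{\rho(x,t-\gamma),\rho'(x,t)\}^{-2}.
\]
\item Let $\rho_*>0$, and let $t_1-t_0$ be small depending on $\rho_*$. Every point of $\D\cap\{t\le t_1\}$ with $\rho,\rho'\ge\rho_*$ lies within distance $C(\rho_*)(t_1-t_0)^{1/2}\delta$ of both tracks.
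\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{thm:uniq}}
Let $S'$ be a weak solution, and suppose that the maximal time $t_0$ up to which $S'=S$ is less than $T$. By \eqref{open}, $S'$ is a neck solution beyond $t_0$. It suffices to show that $\delta:=\delta(t_1)$ vanishes for some $t_1>t_0$. Indeed, then $\chi=\chi'$ up to $t_1$, and Proposition \ref{prop:diff}(a), with arbitrarily small $\delta$, gives $U=U'$. So assume $\delta>0$.

Let $\Sigma=\{x:\Theta(x,t_0)>1\}$ be the common singular set at time $t_0$, and let $\Sigma_a$ be its open $a$-neighbourhood. If $\Sigma$ is empty, as it is for $t_0=0$, Proposition \ref{prop:diff}(b) gives $\delta\le\delta/2$ for $t_1$ close to $t_0$. We may thus assume $\Sigma\ne\emptyset$.

\medskip
\emph{Step 1 -- Arrival times.} Near each point of $\Sigma\times\{t_0\}$, Proposition \ref{prop:struct} shows that $V$ has the single sign of $H$, and that $|V|\ge c/\rho\ge1$, $\mu$-almost everywhere. Hence the measure
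\[
\partial_t\chi+z\cdot\nabla\chi=(V-z\cdot\n)\mu
\]
has that sign on any small neighbourhood, for all $z\in\R^3$ with $|z|\le c/\sup\rho$. It follows that, for some $a_0>0$, the part of $\M$ in $\Sigma_{a_0}\times(t_0-2a_0,t_0+2a_0)$ is the graph $t=u(x)$ of a $1$-Lipschitz function. The phase into which the mean curvature vector points is $\{t<u(x)\}$.

The function $u$ is differentiable. We have $|\nabla u|=1/|V|\le C\rho$ at regular points and $\nabla u=0$ at singular points. It has no local minimum, because $\Theta\ge1$ makes each point of $\M$ a limit of earlier ones. The same holds for $S'$, with a function $u'$ and the same phase. Moreover $u=u'$ wherever one of them is at most $t_0$. Set
\[
\ell=\ell(a)=\sup_{x\in\Sigma_{3a}}\big(\rho(x,u(x))+\rho'(x,u'(x))\big),\qquad\text{so that }\ell\to0\text{ as }a\to0 .
\]
We will choose $\Lambda$ large, then $a$ small, and finally $t_1$ close to $t_0$. Put $\eta=\Lambda\delta\le a$.

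\medskip
\emph{Step 2 -- Choice of the delay.} Let $g=\min\{u',t_1\}-u$. If $g(x)>0$, the vertical segment of length $g(x)$ above $(x,u(x))$ lies in $\D$. Its midpoint is at distance at least $g(x)/3$ from $\M$ and from $\{t=t_1\}$. Hence $g\le3\delta$ on $\Sigma_{3a}$. Outside $\Sigma_a$, the scales $\rho$ and $\rho'$ are bounded below for times near $t_0$. So, by Proposition \ref{prop:diff}(b), the points of $\D\cap\{t<t_1\}$ outside $\Sigma_a$ are within $\delta/12$ of both tracks. In particular $g\le\delta/4$ on $\Sigma_{3a}\setminus\Sigma_a$. Define
\[
\gamma=\max\big\{\min\{u'(y),t_1\}-u(x):\ y\in\overline{\Sigma_{2a}},\ |x-y|\le\eta\big\}.
\]
For such pairs, $|u(x)-u(y)|\le C\ell\Lambda\delta\le\delta/4$ if $a$ is small. Thus $\gamma\le4\delta$.

We claim that $\gamma\le\delta/2$. Then $g\le\delta/2$ on $\Sigma_{2a}$, and the same holds with $S$ and $S'$ exchanged. Together with the bound outside $\Sigma_a$, this gives $\delta\le\delta/2$, the desired contradiction.

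\medskip
\emph{Step 3 -- The touching points.} Suppose that $\gamma>\delta/2$, and let $(x,y)$ attain the maximum. Then $g(y)>\delta/4$, so $y\in\Sigma_a$ and $u'(y)>t_0$. The point $x$ minimizes $u$ over $\overline{B_\eta(y)}$ and is not a local minimum. Therefore $|x-y|=\eta$. Also $t:=u'(y)\le t_1$, since otherwise we could move $y$ freely and $x$ would be a local minimum. Set
\[
X=(x,t-\gamma)\in\M,\qquad Y=(y,t)\in\M',\qquad\mathbf e=(y-x)/\eta .
\]
At time $t-\gamma$ the shrinking phase of $S$ contains $B_\eta(y)$. At a spherical or cylindrical singularity this phase has density zero. So $X$ is regular, and $\nabla u(x)$ is a positive multiple of $\mathbf e$.

By maximality, $\min\{u'(y'),t_1\}\le\gamma+u(y'-\eta\mathbf e)$ for $y'$ near $y$, with equality at $y$. Taking $y'=y-\tau\mathbf e$ with $\tau\downarrow0$, we get $|\nabla u'(y)|\ge|\nabla u(x)|>0$. Thus $Y$ is regular and
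\begin{equation}\label{speed}
|V'(Y)|\le|V(X)| .
\end{equation}
Maximality also shows that the surfaces $\{u=t-\gamma\}$ near $x$ and $\{u'=t\}$ near $y$ are at distance exactly $\eta$. Both have inner normal $\mathbf e$. Let $\II,\II'$ be their second fundamental forms with respect to $\mathbf e$. The second variation of the squared distance gives, for tangent vectors $\omega,\omega'$,
\[
|\omega-\omega'|^2+\eta\big(\II'(\omega',\omega')-\II(\omega,\omega)\big)\ge0 .
\]
The choice $\omega=\omega'$ yields $\II'\ge\II$. Let $k$ be the largest eigenvalue of $\II'$, and let $\hat\rho=\min\{\rho(X),\rho'(Y)\}\le\ell$. Then $k\ge c/\hat\rho$ by Proposition \ref{prop:struct}(b). Take for $\omega'$ a unit eigenvector for $k$, and $\omega=(1+\eta k)\omega'$. We find $\II(\omega',\omega')\le k/(1+\eta k)$, and hence
\[
\tr\II'-\tr\II\ge\frac{\eta k^2}{1+\eta k}\ge c\min\{\eta\hat\rho^{-2},\hat\rho^{-1}\}.
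\]
On the other hand, \eqref{speed} and the motion law bound the left-hand side by $2|U(X)-U'(Y)|$. Therefore
\begin{equation}\label{touch}
c\min\{\eta\hat\rho^{-2},\hat\rho^{-1}\}\le|U(X)-U'(Y)| .
\end{equation}

\emph{Step 4 -- Conclusion.} If $\hat\rho\le2\eta$, then \eqref{touch} and Proposition \ref{prop:struct}(d) give $c/\hat\rho\le C\log(2/\hat\rho)$. This is false for small $\ell$. If $\hat\rho>2\eta$, we insert $U(y,t-\gamma)$ and use Propositions \ref{prop:struct}(d) and \ref{prop:diff}(a):
\[
c\Lambda\delta\hat\rho^{-2}\le C\Lambda\delta\hat\rho^{-1}+C\delta\hat\rho^{-2},\qquad\text{so that}\qquad c\le C\ell+C/\Lambda .
\]
The constants do not depend on $\Lambda$, $a$ or $t_1$. This is false for $\Lambda$ large and $a$ small, and the claim follows.\qed

\subsection{Proof of Proposition \ref{prop:diff}}
Let $S_1=S(\cdot-\gamma)$ and $S_2=S'$. Since the system is autonomous, both are solutions. We write $\jump{\cdot}$ for the difference of corresponding quantities, and $\rho=\min\{\rho_1,\rho_2\}$. This function also satisfies \eqref{pack}.

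A point of $\M$ outside $\M'$ lies in $\overline\D$, and vice versa. Further, if $\chi(x,t-\gamma)\ne\chi(x,t)$, the vertical segment between these points meets $\M$. After replacing $\delta$ by $5\delta$, we thus have
\begin{equation}\label{close}
\text{each point of $\M_1\cup\M_2\cup\{\chi_1\ne\chi_2\}$ with $t<t_1-\delta$ is within $\delta$ of both tracks.}
\end{equation}

If $t_0=0$, let $\zeta\equiv1$. Otherwise fix $t_*\le t_0/3$ such that $S$ is regular on $[0,3t_*]$. Let $\zeta(t)$ be a smooth cutoff, equal to $0$ for $t\le t_*$ and to $1$ for $t\ge2t_*$. We estimate
\[
M(t)=\delta^{-1}\sup_{\Omega\times[0,t]}\rho^2\,\zeta\,|\jump U|,\qquad t\le t_1,
\]
which is finite by Proposition \ref{prop:struct}(d). Duhamel's formula gives
\begin{equation}\label{Duhdiff}
\zeta\jump U=K*(\zeta'\jump U)-\nabla K*(\zeta\jump{\ve\otimes U})+K*(\zeta\jump F).
\end{equation}
On the support of $\zeta'$ we have $\jump U=\partial_tJ$, with $J(t)=-\int_{t-\gamma}^tU\,ds$ and $\|J\|_{C^\alpha}\le C\delta$. The velocity part of $J$ is divergence free, so $K$ acts on it as a heat kernel. By Schauder estimates, the first term in \eqref{Duhdiff} is at most $C\delta$.

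\medskip
\emph{Step 1 -- Graphs.} There are $L$ and $c_1$ such that the following holds when $L\sqrt\delta\le r\le c_1\rho(X)$. In $Q_{3r}(X)\cap\{t\le t_1\}$, either both tracks are absent and $\chi_1=\chi_2$, or they are given by equally oriented graphs $f_1,f_2$ over a common plane. In the second case the rescaled graphs are bounded in $C^{2,\alpha}$, and
\begin{equation}\label{height}
|f_1-f_2|\le C\delta/r .
\end{equation}
Indeed, if one track is present, so is the other by \eqref{close}. By Proposition \ref{prop:struct}(a), each is a single graph on a scale comparable to $\rho(X)$, moving with speed at most $C/\rho$. A Euclidean space-time distance $\delta$ thus amounts to a height $C\delta/\rho\le C\rho/L^2$. So their planes are close when $L$ is large. The speed bound extends \eqref{height} over the last time interval of length $\delta$, and \eqref{close} fixes the orientation.

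Now fix $X=(x,t)$ with $\rho(X)>0$. Let $r=\max\{c_2\rho(X),L\sqrt\delta\}$, where $c_2\le c_1$ will be chosen in Step 3. With smooth cutoffs, write $K=K_0+\sum_RK_R$. Here $K_0$ is supported in $\{|Y|\le r\}$, and $K_R$ in $\{R/4\le|Y|\le R\}$ for $R=2r,4r,\dots$

\medskip
\emph{Step 2 -- The far field.} Cover $Q_R(X)$ by Whitney cylinders $Q_j$ of radius
\[
r_j\simeq\max\{L\sqrt\delta,\min\{c_1\rho,R\}\},
\]
with a subordinate partition of unity $\omega_j$. By \eqref{pack}, $\sum_jr_j^2\le CR^2$. We claim that, for every $\phi$ that is $C^1$ in space and vanishes for times after $t_1$,
\begin{equation}\label{cell}
\begin{gathered}
\Big|\int\omega_j\phi\,d\jump{P\mu}\Big|\le C\delta r_j^2\big(\sup|\phi|+r_j\sup|\nabla\phi|\big),\\
\int_{Q_j\cap\{t\le t_1\}}(r_j^{-1}+|U_1|)\,|\jump\chi|\,dx\,dt\le C\delta r_j^2 .
\end{gathered}
\end{equation}
If $r_j\simeq\sqrt\delta$, this follows from $\mu_i(Q_j)\le Cr_j^4$ and $\int_{Q_j}\rho^{-1}\le Cr_j^4$. Otherwise Step 1 applies. Then $\{\chi_1\ne\chi_2\}\cap Q_j$ has volume at most $C\delta r_j^3$, which gives the second bound. In graph coordinates, $P\mu_i=\mathcal P(\nabla f_i)\,dy\,ds$ with $\mathcal P$ smooth. We write
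\[
\mathcal P(\nabla f_1)-\mathcal P(\nabla f_2)=\mathcal Q\cdot\nabla(f_1-f_2),\qquad|\mathcal Q|+r_j|\nabla\mathcal Q|\le C .
\]
An integration by parts and \eqref{height} give the first bound.

We now use the divergence form of $F$ in \eqref{Fsharp} and move the derivatives onto $\zeta K_R$. The time derivative falls only on the heat block, which is smooth. Summing \eqref{cell} over $j$, and then over $R$, we obtain
\begin{equation}\label{far}
\sum_R|K_R*(\zeta\jump F)|(X)\le C\delta r^{-2}+C\int_{s<t}|X-Y|^{-4}\zeta|\jump U|(Y)\,dY,\qquad Y=(y,s).
\end{equation}

\emph{Step 3 -- The near field.} Suppose first that $r=L\sqrt\delta$. We estimate the two solutions separately, splitting $K_0$ at distance $c\rho(X)$ and using Lemma \ref{lem:pot}(a) on the shells:
\[
|K_0*(\zeta F_i)|(X)\le C\log\big(2+r/\rho(X)\big)\le C\delta\rho(X)^{-2}.
\]

Suppose next that $r=c_2\rho(X)$ and that the tracks are present. Rescale by $r$, marking rescaled quantities by a tilde, and put $E=\delta/r^2$ and $z=\zeta(\tilde f_1-\tilde f_2)$. Then $|z|\le CE$ by \eqref{height}. The fields $\widetilde U_i$ are bounded and Lipschitz in space, and up to time $t$
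\[
\zeta|\widetilde U_1-\widetilde U_2|\le Cr\,M(t)\,\delta\rho(X)^{-2}=:E' .
\]
Subtracting the equations \eqref{graph}, we see that $z$ solves a linear uniformly parabolic equation. Its leading coefficients are H\"older continuous, its lower-order coefficients are bounded, and its right-hand side is at most $C(E+E')$. If the cylinder reaches the initial time, $z$ vanishes there. Interior estimates on the backward cylinder of radius $2$ give
\begin{equation}\label{W2p}
\|z\|_{W^{2,1}_8}\le C(E+E').
\end{equation}
By scaling, $K_0*(\zeta F_i)(X)=\mathcal L[\tilde f_i,\zeta g_i]$. The density $g_i$ is the product of the cutoff, the area element and $(\sigma\widetilde H_i\n_i,-\lambda(\widetilde H_i+\tilde\theta_i))$. It is bounded in $C^\alpha$, and $\|\zeta(g_1-g_2)\|_{L^8}\le C(E+E')$ by \eqref{W2p}. Lemma \ref{lem:layer} yields
\[
|K_0*(\zeta\jump F)|(X)\le C(E+E')\le\big(Cc_2^{-2}+Cc_2M(t)\big)\,\delta\rho(X)^{-2}.
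\]
Here $C$ does not depend on $c_2$, and we fix $c_2$ so that $Cc_2\le\frac14$.

\medskip
\emph{Step 4 -- Conclusion.} Since $|U_i|\le C\rho^{-1/2}$, formula \eqref{Duhdiff} and Steps 2 and 3 give
\[
\delta^{-1}\rho^2\zeta|\jump U|(X)\le C+\tfrac14M(t)+C\rho(X)^2\int_{s<t}|X-Y|^{-4}\rho(Y)^{-5/2}M(s)\,dY .
\]
Summing over shells and using $\int_{Q_R}\rho^{-3}\le CR^2$, we find $\int|X-Y|^{-4}\rho(Y)^{-3}\,dY\le C\rho(X)^{-2}$. By H\"older's inequality,
\[
\int_{t-\tau<s<t}|X-Y|^{-4}\rho(Y)^{-5/2}\,dY\le C\tau^{1/12}\rho(X)^{-5/3}.
\]
For a fixed small $\tau$ it follows that $M(t)\le C+\frac12M(t)+CM(t-\tau)$, where $M=0$ for negative times. Iterating in steps of length $\tau$, we get $M(t_1)\le C$. This is (a).

For (b), take $\gamma=0$. By Step 1, the point in question lies between two graphs. By \eqref{W2p}, $f_1-f_2$ has norm at most $C(\rho_*)\delta$ in $W^{2,1}_8$, so it is $\frac12$-H\"older in time with a constant of the same size. It vanishes at time $t_0$, and (b) follows.\qed

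\section{Sharp interface limit}\label{sec:sharp}
For fixed $\eps$, system \eqref{NS}--\eqref{heat} has a unique local smooth solution, with $|\vp|<1$, which can be continued while $U$ stays bounded. By Lemma \ref{lem:disc}, for small $\eps$ it exists as long as the continuous function $\N$ stays below a given level.

\subsection{Intermediate results}
\begin{lemm}[Parity]\label{lem:parity}
Let $\vp_k$ be as in Theorem \ref{A:RS}, with $[\nabla\vp_k]_{1/2}\le C\eps_k^{-3/2}$ and $\psi(\vp_k)\to\chi$ in $L^1$. If the limit varifold $\mu$ has unit density, then $\mu=|\nabla\chi|$.
\end{lemm}

\begin{prop}[Compactness]\label{prop:comp}
Consider converging data and $\eps_k\to0$. Suppose that $T_k\to T'<\infty$ and $\N_k(T_k)\le N$. Along a subsequence, $(\psi(\vp_k),U_k)\to(\chi,U)$ in $L^p(\Omega)$ for all $p<\infty$, uniformly in time, and $\mu_t^k\to\mu_t$ for all $t<T'$. Moreover:
\begin{enumerate}[label=(\alph*)]
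\item $\mu_t$ is integral for a.e.\ $t$, and \eqref{mono} holds with $\eps=0$.
\item After changing $\mu_t$ at countably many times, the limit is a weak solution on every interval $[0,T'')$ on which $\Theta<2$.
\item If $T'=0$, or if the limit is a weak solution on $[0,T')$, then
\[
\limsup_k\N_k(T_k)\le C_*\big(1+\N(T')\big).
\]
Here $C_*$ depends only on $A_0$ and $d_0$, and $\N(T')$ is understood as a limit from the left if $T'>0$.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{thm:limit}}
Given $N$, $T$ and a sequence as in Proposition \ref{prop:comp}, let $T_k$ be the first time at which $\N_k=N$, or $T_k=T$ if there is none before $T$. We may assume $T_k\to T'$. We first observe that \emph{the limit coincides with any neck solution $S$ on their common interval of definition}. Indeed, suppose they agree up to an interior time $t_0\ge0$. By \eqref{open} and Proposition \ref{prop:comp}(b), the limit is a weak solution beyond $t_0$. By Theorem \ref{thm:uniq}, it agrees with $S$ there.

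\medskip
\emph{Proof of 1).} Take $N>C_*(1+\N(0))$ and $T=1$. Proposition \ref{prop:comp}(c) excludes $T'=0$. So the limit is a neck solution for a short time, and uniqueness defines a maximal one. Suppose that $T^*<\infty$, that $\N(T^*)<\infty$, and that $\Theta<\Upsilon$ at time $T^*$. Take $N>C_*(1+\N(T^*))$ and $T=T^*+1$. If $T'\le T^*$, the limit equals $S$, and (c) contradicts $\N_k(T_k)=N$. Hence $T'>T^*$. By \eqref{open}, the limit extends $S$ as a neck solution, contradicting maximality.

\medskip
\emph{Proof of 2).} Let $T<T^*$ and $N>C_*(1+\N(T))$. Every subsequential limit equals $S$ on $[0,T')$. By (c), $T_k=T$ for large $k$. The limit does not depend on the subsequence, so the whole family converges. Dominated convergence gives \eqref{encon}.

\medskip
\emph{Proof of 3).} The previous argument allows the data to vary with $k$. Hence, for $j$ large and $\eps$ small independently of $j$, the phase-field solutions with the $j$-th data satisfy $\N(T)\le N$. Let $\eps\to0$ with $j$ fixed. The resulting limits $S_j$ satisfy \eqref{mono} with a uniform constant, and by a diagonal argument they converge to $S$. It follows from \eqref{mono} that $\limsup\Theta_j(X_j)\le\Theta(X)$ whenever $X_j\to X$ and $X$ has positive time. Near $t=0$ we have $\Theta_j\le1+C\sqrt t$. Thus $\Theta_j<\Upsilon$ up to time $T$ for large $j$, and $S_j$ is a neck solution.\qed

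\subsection{Proof of Corollary \ref{cor:gen}}
Let $\partial A_0$ be as in Theorem \ref{A:gen}. For $\sigma=\lambda=0$ and $U_0=0$ we have $U=0$, and the maximal neck solution is a Brakke flow of unit density. By the avoidance principle it is supported in the level set flow of $\partial A_0$. So $\Theta\le\sqrt{2\pi/e}$ up to and including time $T^*$. Huisken's formula bounds $\N$. Hence $T^*=\infty$, and the interface disappears before time $1/2$.

By Theorem \ref{thm:limit}, for small $\sigma,\lambda,U_0$ the solution exists beyond time $1$, and $U(1)$ is small in $L^8$. By the upper semicontinuity just used, $\Theta(\cdot,1)<1$, so the interface has disappeared. From then on we solve the Navier--Stokes and heat equations with small data, and their solution is global.\qed

\subsection{Proof of intermediate results}
\subsubsection{Proof of Lemma \ref{lem:parity}}
Since $|\nabla\psi(\vp_k)|\le e_k$, we have $|\nabla\chi|\le\mu$. Suppose equality fails. Then there is a point where $\mu$ has a tangent plane of multiplicity one, say $\{x_3=0\}$, and where $\chi$ has density $0$ or $1$. By symmetry, assume the density is $0$. Blow up along a diagonal sequence; the bound on $\int\sH^2$ is scale invariant. We obtain a new sequence with $\mu_k\to\mathcal H^2\llcorner\{x_3=0\}$ and
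\begin{equation}\label{small}
|\xi_k|+\eps_k|\nabla'\vp_k|^2+\psi(\vp_k)\to0\quad\text{in }L^1_{loc},\qquad\nabla'=(\partial_1,\partial_2).
\end{equation}
Let $g_k(x')=\int\omega(x_3)e_k\,dx_3$, with a cutoff $\omega$ equal to $1$ on $[-1,1]$. The last identity in \eqref{ident} gives $\nabla'g_k=\dv'Z_k+z_k$, where $Z_k\to0$ and $z_k$ is bounded in $L^1_{loc}$. By Theorem \ref{A:const}, $g_k\to1$ in $L^1_{loc}$.

Multiplying the definition of $\sH$ by $\phi\vp(1-\vp^2)$, for a test function $\phi$, we get
\[
\int\phi\big((1-3\vp_k^2)m_k^2-2\vp_k^2b_k^2\big)=O(\eps_k),\qquad\text{hence}\qquad\int\phi(1-5\vp_k^2)\,d\mu_k\to0 .
\]
So a fixed fraction of the energy lies in $\{|\vp_k|\le\frac12\}$. As the $g_k$ are equi-integrable, the vertical lines over the unit disc that meet this set in $\{|x_3|\le\frac12\}$ have measure bounded below. Among them choose lines along which $g_k\to1$ and \eqref{small} holds in $L^1(-1,1)$.

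On such a line, $\vp_k$ rises from near $-1$ to a maximum of at least $-\frac12$, and returns to near $-1$. Suppose that the maximum stays away from $1$. Since $\partial_3\vp_k=0$ there, the H\"older bound gives $W/\eps_k-\frac{\eps_k}2|\partial_3\vp_k|^2\ge c/\eps_k$ on a segment of length $c\eps_k$. This contradicts \eqref{small}. So the maximum tends to $1$, and $g_k\ge\int_{-1}^1|\partial_3\psi(\vp_k)|\ge2-o(1)$ on these lines. This contradicts $g_k\to1$.\qed

\subsubsection{Proof of Proposition \ref{prop:comp}}
By \eqref{ident} and Lemma \ref{lem:pot}(a), $\psi(\vp_k)$ is bounded in $L^\infty(BV)\cap C^{1/2}(L^1)$. Lemma \ref{lem:pot}(b) gives the convergence of $U_k$. Testing the equations with $U_k$ bounds $\nabla U_k$ in $L^2$. By \eqref{epsBrakke}, $t\mapsto\int\phi\,d\mu^k_t$ is nonincreasing up to an equicontinuous error, for $0\le\phi\in C^2(\Omega)$. So Helly's theorem gives the convergence of $\mu_t^k$ for all $t$.

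Inequality \eqref{mono} passes to the limit. By Fatou's lemma, Theorem \ref{A:RS} applies for a.e.\ $t$ along a subsequence depending on $t$. This proves (a). That theorem also shows that $\|\xi_k(t)\|_{L^1}\to0$ uniformly over the times at which $\int\sH_k^2\le j$. The other times have measure at most $C/j$. Thus $\xi_k\to0$ in $L^1$ and $m_k-b_k\to0$ in $L^2$ on space-time.

The sources $F_k$ converge weakly to a measure with density in $L^2(\mu)$. So $U$ satisfies the balance laws with this source, and has the decomposition of Lemma \ref{lem:pot}(b). For fixed $r$, the continuous parts $U_{k,r}$ converge uniformly to $U_r$. The remainders are uniformly small in $L^p(\mu^k)$ as $r\to0$, by interpolation. Therefore $U_k\to U$ strongly in the sense of measure-function pairs, in every $L^p$ with $p<\infty$.

Where $\Theta<2$ the multiplicity is one, so $\mu_t=|\nabla\chi(t)|$ for a.e.\ $t$ by Lemma \ref{lem:parity}. Hence $|\nabla\psi(\vp_k)|=m_kb_k\to|\nabla\chi|$. By Reshetnyak's continuity theorem, $\n_k\to\n$ strongly in the same sense. The last identity in \eqref{ident} now gives $\sH_km_k\n_k\to\dv(P\mu)=H\n\mu$, and $\liminf\int\phi\sH_k^2\ge\int\phi H^2d\mu$ for $\phi\ge0$. Apart from $\phi\sH_k^2$, every term in \eqref{epsBrakke}, in \eqref{Feps} and in $\partial_t\psi(\vp_k)=b_k\sV_k$ contains $\sH_k$ at most linearly, multiplied by strongly convergent factors. Passing to the limit gives \eqref{Brakke}, \eqref{Fsharp} and the motion law. Choosing the left-continuous representative of $\mu_t$, we obtain (b).

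In (c), the two norms of $U_k$ converge to those of $U$. Here the uniform $L^p$ bounds control the times near $T'$. For $r\le\eps_k$ the area ratios are bounded by an absolute constant, since $e_k\le2/\eps_k$. For $\eps_k<r\le1$ we use \eqref{mono}:
\[
r^{-2}\mu_t^k(B_r(x))\le C_1\big(\Theta^k_s(x,r^2+t-s)+C(t-s)^{1/2}+o(1)\big),
\]
with $C_1$ absolute. Fix $\tau$ so small that $C(3\tau)^{1/2}\le1$. For $t\le3\tau$ take $s=0$; then $\Theta_0^k$ is bounded in terms of $A_0$ and $d_0$. Otherwise take $s<T'$ from a fixed finite set of continuity times of $\mu_t$, with $\tau\le t-s\le3\tau$. Then $\Theta_s^k$ converges to $\Theta_s$ uniformly in the relevant range of arguments, and $\Theta_s$ is at most an absolute multiple of $\N(T')$. This proves (c).\qed

\appendix
\section{Results from geometric measure theory}
A \emph{flow with forcing $u$} is a family of integral $2$-varifolds that satisfies Brakke's inequality with velocity equal to the mean curvature vector plus $u^\perp$. A weak solution is such a flow, with $u=\ve+\theta\n$. The first statement is the sequential form of \cite[Theorem 8.7]{KT}; see also \cite{ST}.

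\begin{teor}[Local regularity]\label{A:KT}
Let unit density flows with uniformly bounded area ratios, and with $\|u_k\|_{L^8(\mu_k)}\to0$, converge in an open space-time set to a smooth flow of multiplicity one. On compact subsets and for large $k$, their tracks are graphs over the limit, bounded in $C^{1,1/2}$. If $u_k=0$, they are smooth.
\end{teor}

The entropy of a flow is the supremum of all the ratios $\Theta_t(x,\tau)$. A flow is \emph{unit-regular} if it is smooth near each point of density one, and \emph{cyclic} if almost all its time slices have no boundary modulo $2$.

\begin{teor}[{\cite[Theorem 1.2 and its corollaries]{CHH}, using \cite{BW}}]\label{A:CHH}
There is $\Upsilon\in(\sqrt{2\pi/e},2)$ such that every nonempty ancient, unit-regular, cyclic, integral Brakke flow in $\R^3$ with entropy less than $\Upsilon$ is a static plane, a round shrinking sphere, a round shrinking cylinder, a translating bowl or an ancient oval.
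\end{teor}

\begin{teor}[Compactness \cite{I2,Wh}]\label{A:comp}
Flows with locally bounded mass and with forcing tending to zero in $L^2_{loc}(\mu_k)$ subconverge to an integral Brakke flow. If $\mu^k_t=|\nabla\chi_k(t)|$ and $\chi_k(t)\to\chi(t)$ in $L^1_{loc}$, then for a.e.\ $t$ the limit has odd multiplicity exactly on the reduced boundary of $\{\chi(t)=1\}$, up to a null set.
\end{teor}

In \cite{I2} there is no forcing. The proof is unchanged here, since $\int H^2d\mu_k$ is locally bounded and so the forcing terms in Brakke's inequality tend to zero.

\begin{teor}[R\"oger--Sch\"atzle \cite{RS}]\label{A:RS}
In dimension three, let $\eps_k\to0$, and let $\vp_k$ satisfy $\int(e_k+\sH_k^2)\,dx\le C$ and $e_k\,dx\to\mu$. Then $\xi_k\to0$ in $L^1$, and $\mu$ is an integral varifold with mean curvature in $L^2(\mu)$. The varifolds with weight $e_k\,dx$ and tangent planes $\n_k^\perp$ converge to it.
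\end{teor}

\begin{teor}[Allard's strong constancy lemma \cite{Al}]\label{A:const}
Let $g_k\ge0$ be bounded in $L^1_{loc}$, with $\nabla g_k=\dv Z_k+z_k$. If $Z_k\to0$ and $z_k$ is bounded in $L^1_{loc}$, then $(g_k)$ is precompact in $L^1_{loc}$.
\end{teor}

\begin{teor}[{\cite[Theorem 1.1 and Remark 1]{CCMS}, using \cite{BK,CHH,HW}}]\label{A:gen}
For an open and dense set of smooth closed embedded surfaces in $\R^3$, the level set flow is the support of a unit-regular integral Brakke flow whose singularities are all spheres or cylinders of multiplicity one.
\end{teor}

\end{document}
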